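\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}

\def\R{{\mathbb R}}
\def\E{\mathscr{E}}
\def\eps{\varepsilon}
\def\hh{{\mathbf h}}
\newcommand{\flow}[1]{\overset{#1}{\rightsquigarrow}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Mean curvature flow using heat kernels]{Mean curvature flow and minimal hypersurfaces using heat kernels in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The goal of this paper is to obtain the gradient flow of the perimeter, and stationary sets for it, from the heat semigroup of a metric measure space. On every $\RCD(K,\infty)$ space we construct a level set mean curvature flow. We prove that it is unique, decreases the perimeter, and is stable under convergence of the spaces. The flow is the limit of the Merriman--Bence--Osher thresholding scheme, and we find the best constant in the error estimate. This estimate is independent of the dimension and holds through singularities. We also prove that every compact $\RCD(K,N)$ space with more than one point contains a weak minimal hypersurface whose area is positive and at most the width of the space.
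\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the motion of sets by mean curvature in a metric measure space $(X,d,\mu)$, and its relation to the heat semigroup $(T_t)_{t>0}$. Marola, Miranda and Shanmugalingam \cite{MMS} showed that, in a doubling space with a $1$-Poincar\'e inequality, the short-time behavior of $T_t\chi_E$ detects finite perimeter. Under the Bakry--\'Emery condition they recovered the total variation exactly. We work under this curvature condition, in the form $\RCD(K,\infty)$ and without doubling, and pass from the value of the perimeter to its gradient flow and its stationary sets.

Let $M_hf(x)$ be the median of $f$ with respect to the heat kernel measure $p_h(x,\cdot)$. First, we prove in Theorem~\ref{thm:main} that for every Lipschitz function $f$ the iterates $M_{t/n}^nf$ converge uniformly. Their limit $u(t,\cdot)=S_tf$ is the unique solution, with initial value $f$, of a weak formulation of
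\begin{equation}\label{eq:level}
\partial_tu=|Du|\,\dv\Big(\frac{Du}{|Du|}\Big).
\end{equation}
We also determine the smallest possible error constant for each choice of time steps. For $K\ge0$ it gives
\begin{equation}\label{eq:rate}
\|S_{nh}f-M_h^nf\|_\infty\le\big(\sqrt{h\log(2n)}+\sqrt{2h}\,\big)\Lip(f),
\end{equation}
and the leading term $\sqrt{h\log n}$ is attained already on the real line.

Second, we show that $S_t$ has the properties expected of mean curvature flow. It satisfies the avoidance principle (Corollary~\ref{cor:avoid}). It is stable under convergence of the spaces, collapsing included, and on a smooth manifold it solves \eqref{eq:level} in the viscosity sense (Theorems~\ref{thm:stab} and~\ref{thm:smooth}). A level set that moves loses perimeter, in a quantitative way (Theorem~\ref{thm:per}).

Third, we prove in Theorem~\ref{thm:minmax} that a compact space of finite width contains a stationary set $\Sigma$ of positive and finite area. To our knowledge, neither a well-posed mean curvature flow nor a min-max existence theorem was available on $\RCD$ spaces.

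\subsection{Ledoux's functional and thresholding}
Ledoux \cite{L} related the perimeter $P(E)$ to the quantity
\[
H_h(E)=\int_{X\setminus E}T_h\chi_E\,d\mu .
\]
After \cite{MMS}, this relation was studied under a weak Bakry--\'Emery condition in \cite{ABCRST}, and the limit $\sqrt{\pi/h}\,H_h(E)\to P(E)$ was established on $\RCD(K,N)$ spaces in \cite{BPP}. The thresholding scheme of Merriman, Bence and Osher \cite{MBO} replaces $E$ by $\{T_h\chi_E>1/2\}$, and $M_h$ performs this step on all superlevel sets of a function at once. Esedo\=glu and Otto \cite{EO} observed that thresholding decreases $H_h$.

Convergence of the scheme in Euclidean space is due to Evans \cite{Ev} and to Barles and Georgelin \cite{BG}; for closed weighted manifolds see \cite{LL}. These proofs use expansions at smooth test functions and give no rate. Rates are known as long as the flow is smooth \cite{Is,SY}. As far as we know, \eqref{eq:rate} is the first rate valid through singularities, even in Euclidean space.

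\subsection{Distance formulation of the flow}
Equation \eqref{eq:level} was solved by Chen, Giga and Goto \cite{CGG} and by Evans and Spruck \cite{ES}, and on manifolds by Ilmanen \cite{Il}. For the avoidance principle on manifolds with a Ricci bound see \cite{HW}. A metric space has no smooth test functions, but it has distance functions. Soner \cite{So} described the Euclidean flow by requiring the distance from $E_t$ to be a supersolution of the heat equation away from $E_t$. This idea was applied to thresholding in \cite{GIO} and to crystalline flows in \cite{CMP}.

Our definition is an integrated form of Soner's. We ask that the distance from $E_s$, as a random variable under $p_{t-s}(x,\cdot)$, be stochastically no larger than in a one-dimensional model. The main observation is that the thresholding scheme satisfies this inequality \emph{exactly}, with no error term. This follows from two Gaussian inequalities of Bakry and Ledoux \cite{BL}. It allows us to compare schemes with different time steps directly, so that neither compactness nor regularity of the space is needed.

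\subsection{Minimal hypersurfaces}
Every closed Riemannian manifold contains a minimal hypersurface, by the work of Almgren, Pitts \cite{Pi} and Schoen and Simon \cite{SS}. Guaraco \cite{Gu} gave a proof through the Allen--Cahn approximation of the perimeter. On noncollapsed $\RCD(K,N)$ spaces, Mondino and Semola \cite{MS} proved that the distance from a perimeter minimizing boundary satisfies a Laplacian comparison, which expresses the vanishing of mean curvature. When $K>0$, however, minimization does not produce such boundaries. We obtain the dimension-free form $\Delta d_\Sigma\le-Kd_\Sigma$ of this comparison by a min-max argument for $H_h$. We do not prove any smoothness of $\Sigma$, nor a Brakke inequality for the flow.

\subsection{Organization of the paper}
Section~\ref{sect:prel} contains the notation and the facts about heat kernels, medians and perimeter that we use. The flow is constructed in Section~\ref{sect:flow}. Section~\ref{sect:stab} treats stability and smooth spaces, Section~\ref{sect:per} the perimeter, and Section~\ref{sect:min} minimal hypersurfaces. The Bakry--Ledoux inequalities are proved in the appendix in the form needed here.

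\section{Basic concepts}\label{sect:prel}

\subsection{Standing assumptions}
{\it From now on $K$ is a real number and $(X,d,\mu)$ is an $\RCD(K,\infty)$ space whose measure has full support.}

Thus $(X,d)$ is complete and separable, $\mu$ is finite on bounded sets, the Lott--Sturm--Villani condition ${\rm CD}(K,\infty)$ holds, and the Cheeger energy is a quadratic form $\E(f,g)=\int_XDf\cdot Dg\,d\mu$ on $W^{1,2}(X)$. For the equivalence with the Bakry--\'Emery condition see \cite{AGS2}. The space $X$ is a length space, but it need not be locally compact. We call it proper if closed balls are compact.

We write $d_E=\dist(\cdot,E)$, with $d_\emptyset=\infty$, and $K^-=\max\{-K,0\}$. The Lipschitz constant of $f$ is $\Lip(f)$ and its slope is $\lip f$. Let $G$ be a standard Gaussian random variable, $\Phi$ its distribution function, and $I=\Phi'\circ\Phi^{-1}$. We put
\[
\sigma_t=\Big(\frac{1-e^{-2Kt}}{K}\Big)^{1/2},\qquad\text{with }\sigma_t=\sqrt{2t}\ \text{ if }K=0 .
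\]

\subsection{The heat semigroup}
\begin{remark}\label{rem:heat}
We use the following facts. For (1)--(3) see \cite{AGS1,AGMR}, and for (4) see \cite{Sa}.
\begin{enumerate}
\item There are probability measures $p_t(x,\cdot)\ll\mu$ such that $T_tg(x)=\int g\,dp_t(x,\cdot)$. The identity $T_{t+s}=T_tT_s$ holds at every point, and $T_t$ is symmetric and preserves integrals.
\item $T_tg$ is continuous for bounded Borel $g$. The map $t\mapsto p_t(x,\cdot)$ is weakly continuous and tends to $\delta_x$ as $t\to0$.
\item If $f\in W^{1,2}(X)$ and $|Df|\le1$, then $f$ has a $1$-Lipschitz representative.
\item $|DT_tg|\le e^{-Kt}T_t|Dg|$ a.e.\ for $g\in W^{1,2}(X)$.
\end{enumerate}
\end{remark}

The next two inequalities go back to \cite{BL}; for $\RCD$ spaces compare \cite{AM,DM}. We set $\Phi^{-1}(0)=-\infty$ and $\Phi^{-1}(1)=\infty$.

\begin{proposition}\label{prop:BL}
Let $t,r>0$ and $x,y\in X$. For every Borel function $0\le g\le1$ and every Borel set $A$,
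\begin{align}
T_tg(x)&\ge\Phi\big(\Phi^{-1}(T_tg(y))-e^{-Kt}d(x,y)/\sigma_t\big),\label{eq:rev}\\
p_t(x,\{d_A\le r\})&\ge\Phi\big(\Phi^{-1}(p_t(x,A))+r/\sigma_t\big).\label{eq:iso}
\end{align}
\end{proposition}

By \eqref{eq:rev}, either $T_tg$ is identically $0$ or $1$, or $\Phi^{-1}(T_tg)$ is Lipschitz with constant $e^{-Kt}/\sigma_t$. In particular $p_t(x,\cdot)$ charges every nonempty open set, and
\begin{equation}\label{eq:grad}
\lip(T_tg)\le\frac{e^{-Kt}}{\sigma_t}I(T_tg),\qquad \Lip(T_tg)\le\frac{e^{-Kt}}{\sqrt{2\pi}\,\sigma_t}.
\end{equation}

\subsection{Medians}
A number $c$ is a median of $f$ under $p_h(x,\cdot)$ if both $\{f\le c\}$ and $\{f\ge c\}$ have measure at least $1/2$. A continuous $f$ has only one median. Indeed, if $c_1<c_2$ were two, then $\{c_1<f<c_2\}$ would be a null open set, and it is nonempty because $X$ is connected. We denote the median by $M_hf(x)$.

The operator $M_h$ preserves order, and $M_h(\phi\circ f)=\phi\circ M_hf$ for continuous monotone $\phi$. Hence it does not increase $\|f-g\|_\infty$. Moreover,
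\begin{equation}\label{eq:MBO}
\{M_hf>c\}=\{T_h\chi_{\{f>c\}}>1/2\}.
\end{equation}

We describe a partition $0=t_0<\dots<t_n=t$ by its steps $\hh=(h_1,\dots,h_n)$, where $h_j=t_j-t_{j-1}$. We put $|\hh|=\max_jh_j$ and $M_\hh=M_{h_n}\cdots M_{h_1}$.

\subsection{The one-dimensional model}
The weighted line $(\R,e^{-Ky^2/2}dy)$ is an $\RCD(K,\infty)$ space, and its heat kernel measure at $a$ is the law of $e^{-Kt}a+\sigma_tG$. For $a\ge0$ let
\[
Y_t^a=|e^{-Kt}a+\sigma_tG|,\qquad Q_t\phi(a)=\mathbb E\,\phi(Y_t^a),\qquad \kappa_t(a,r)=\mathbb P(Y_t^a\le r).
\]
Then $(Q_t)$ is the heat semigroup of the weighted line acting on even functions, and $\kappa_t(a,r)$ is continuous and decreasing in $a$. Let $m_t(a)$ be the median of $Y_t^a$, which is a continuous increasing function of $a$, and put $m_\hh=m_{h_1}\circ\dots\circ m_{h_n}$.

\begin{proposition}\label{prop:model}
For partitions of $[0,t]$ we have $m_\hh(a)\to e^{-Kt}a$ as $|\hh|\to0$. If $\hh$ consists of $n$ steps of length $h$, then
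\begin{equation}\label{eq:mbound}
m_\hh(0)\le e^{K^-t}\sigma_h\Big(1+\sqrt{\tfrac12\log(2n)}\Big).
\end{equation}
If in addition $K=0$, then $m_\hh(0)/\sqrt{h\log n}\to1$ as $n\to\infty$.
\end{proposition}

\begin{proof}
We have $m_h(a)=\sigma_h(b+\eta(b))$, where $b=e^{-Kh}a/\sigma_h$ and $\eta=\eta(b)$ solves
\[
\Phi(\eta)-\tfrac12=\Phi(-2b-\eta).
\]
The function $\eta$ is positive and decreasing, and $\eta(0)=\Phi^{-1}(3/4)<0.7$. Since $1/4\le\Phi'\le1$ on $[0,0.7]$ and $\Phi(-s)\le\frac12e^{-s^2/2}$ for $s\ge0$,
\[
\Phi(-2b-1)\le\eta(b)\le2e^{-2b^2}.
\]
As $m_h$ is increasing, it follows that for every $\beta>0$
\[
e^{-Kh}a\le m_h(a)\le\max\{e^{-Kh}a,\beta\}+2\sigma_he^{-2\beta^2/\sigma_h^2}.
\]
By induction on the number of steps,
\[
e^{-Kt}a\le m_\hh(a)\le\max\{e^{-Kt}a,e^{K^-t}\beta\}+2e^{K^-t}\sum_j\sigma_{h_j}e^{-2\beta^2/\sigma_{h_j}^2}.
\]
For fixed $\beta$ the $j$th term of the sum is $o(h_j)$, which proves the first claim. The choice $\beta^2=\frac12\sigma_h^2\log(2n)$ gives \eqref{eq:mbound}.

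If $K=0$, then $m_\hh(0)=\sqrt{2h}\,b_n$, where $b_0=0$ and $b_{j+1}=b_j+\eta(b_j)$. Therefore $b_n\ge n\eta(b_n)\ge n\Phi(-2b_n-1)$. Together with \eqref{eq:mbound} this yields $2b_n^2/\log n\to1$.
\end{proof}

\subsection{Sets of finite perimeter}
As in \cite{Mi}, the perimeter is defined by relaxation:
\[
P(E)=\inf\Big\{\liminf_{j\to\infty}\int_X\lip g_j\,d\mu\Big\},
\]
where the $g_j$ are Lipschitz and converge to $\chi_E$ in $L^1$ on bounded sets. For $g\in L^1(X)$ with $0\le g\le1$ let
\[
H_h(g)=\int_Xg\,(1-T_hg)\,d\mu ,
\]
so that $H_h(\chi_E)=H_h(E)$. Expanding the quadratic term, we obtain for two such functions the identity of \cite{EO},
\begin{equation}\label{eq:EO}
H_h(g')-H_h(g)=\int_X(g'-g)(1-2T_hg)\,d\mu-\|T_{h/2}(g'-g)\|_{L^2}^2 .
\end{equation}

We shall also use Ledoux's inequality \cite{L,DM}: if $\mu(E)<\infty$, then
\begin{equation}\label{eq:Led}
H_h(E)\le\ell_hP(E),\qquad \ell_h:=\int_0^h\frac{e^{-Ks}\,ds}{\sqrt{2\pi}\,\sigma_s}=(1+o(1))\sqrt{h/\pi}.
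\end{equation}
To see this, note that by \eqref{eq:grad} every Lipschitz $g$ with bounded support satisfies
\[
\int_E(g-T_hg)\,d\mu=\int_0^h\E(T_s\chi_E,g)\,ds\le\ell_h\int_X\lip g\,d\mu .
\]
Take $g=\zeta_Rg_j$, where $0\le g_j\le1$ is as in the definition of $P(E)$ and $\zeta_R$ is a $1/R$-Lipschitz cutoff equal to $1$ on $B(x_0,R)$. Then let $j\to\infty$ and $R\to\infty$.

\section{A characterization of mean curvature flow}\label{sect:flow}

\begin{definition}\label{def:flow}
For $E,F\subset X$ and $\tau>0$ we write $E\flow{\tau}F$ if
\begin{equation}\label{eq:def}
p_\tau(x,\{d_E\le r\})\ge\kappa_\tau(d(x,y),r)\qquad\text{for all }x\in X,\ y\in F,\ r>0 .
\end{equation}
A family of sets $(E_t)_{t\ge0}$ is a \emph{weak flow} if $E_s\flow{t-s}E_t$ whenever $0\le s<t$. A function $u:[0,\infty)\times X\to\R$ is a \emph{level set flow} if the sets $\{u(t,\cdot)\in J\}$ form a weak flow for every open $J\subset\R$.
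\end{definition}

The relation \eqref{eq:def} is preserved if $E$ is enlarged or $F$ is made smaller, and it is preserved under unions. If $F\ne\emptyset$, then $E\ne\emptyset$ and we may replace $d(x,y)$ by $d_F(x)$. Integration over $r$ then gives
\begin{equation}\label{eq:phi}
T_\tau(\phi\circ d_E)\ge(Q_\tau\phi)\circ d_F\qquad\text{for continuous nonincreasing }\phi\ge0 .
\end{equation}
Taking $\phi=\kappa_s(\cdot,r)$ and using the semigroup laws, we see that
\begin{equation}\label{eq:trans}
E\flow{s}E'\ \text{ and }\ E'\flow{t}E''\quad\text{imply}\quad E\flow{s+t}E''.
\end{equation}
In the same way, with $a=d_F(x)$,
\begin{equation}\label{eq:mean}
T_\tau d_E(x)\le\mathbb E\,Y_\tau^a .
\end{equation}
The right side is $e^{-K\tau}a+o(\tau)$, uniformly for $a$ bounded away from $0$. Thus \eqref{eq:def} is an integrated form of the inequality
\[
\partial_td_{E_t}\ge\Delta d_{E_t}+Kd_{E_t}\qquad\text{away from }E_t .
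\]
For $K=0$, $x=y$ and $r\to0$, it says that the heat kernel weighted area of $E$ is at least that of a hyperplane, as in Huisken's monotonicity formula \cite{Hu}.

The following is the main result of the paper.

\begin{theorem}\label{thm:main}
For every Lipschitz function $f$ on $X$ there is exactly one level set flow $u$ with $u(0,\cdot)=f$. Writing $S_tf=u(t,\cdot)$, we have the following.
\begin{enumerate}
\item For every partition $\hh$ of $[0,t]$,
\begin{equation}\label{eq:err}
\|S_tf-M_\hh f\|_\infty\le m_\hh(0)\Lip(f).
\end{equation}
Equality holds for $f(y)=|y|$ on the weighted line.
\item The function $u$ is continuous, $S_{t+s}=S_tS_s$, and $\Lip(S_tf)\le e^{-Kt}\Lip(f)$.
\item $S_t$ preserves order and does not increase $\|f-g\|_\infty$. Moreover, $S_t(\phi\circ f)=\phi\circ S_tf$ for every Lipschitz $\phi:\R\to\R$.
\end{enumerate}
\end{theorem}

\begin{remark}
Estimate \eqref{eq:rate} follows from \eqref{eq:err} and \eqref{eq:mbound}. The flow does not depend on the choice of $K$, since it is the limit of $M_\hh f$. No regularity of $u$ is assumed in the uniqueness statement. By \eqref{eq:MBO}, the thresholding iterates of the set $\{f>0\}$ lie between $\{S_tf>\rho\}$ and $\{S_tf>-\rho\}$, where $\rho=m_\hh(0)\Lip(f)$.
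\end{remark}

The proof rests on two propositions. The first says that one step of the scheme satisfies \eqref{eq:def}.

\begin{proposition}\label{prop:step}
Let $f$ be Lipschitz. Then $\Lip(M_hf)\le e^{-Kh}\Lip(f)$, and
\[
\{f=c\}\flow{h}\{M_hf=c\}\qquad\text{for every }c\in\R .
\]
\end{proposition}

\begin{proof}
Let $x,y\in X$ and $c=M_hf(y)$. Put $A=\{f\ge c\}$, $B=\{f\le c\}$ and $\Sigma=\{f=c\}$. Since $c$ is a median, there is $\theta\in[0,1]$ such that $g=\chi_{\{f>c\}}+\theta\chi_\Sigma$ satisfies $T_hg(y)=1/2$. By \eqref{eq:rev},
\[
T_hg(x)=\Phi(z)\qquad\text{with}\qquad|z|\le e^{-Kh}d(x,y)/\sigma_h .
\]
Now $g\le\chi_A$ and $1-g\le\chi_B$, so $p_h(x,A)\ge\Phi(z)$ and $p_h(x,B)\ge\Phi(-z)$. Hence \eqref{eq:iso} gives, for $r>0$,
\begin{equation}\label{eq:two}
p_h(x,\{d_A>r\})\le\Phi(-z-r/\sigma_h),\qquad p_h(x,\{d_B>r\})\le\Phi(z-r/\sigma_h).
\end{equation}
Every curve from $A$ to $B$ meets $\Sigma$. As $X=A\cup B$ is a length space, it follows that $d_\Sigma=\max\{d_A,d_B\}$. Adding the two inequalities in \eqref{eq:two}, we get
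\[
p_h(x,\{d_\Sigma>r\})\le\mathbb P(|z+G|>r/\sigma_h)\le1-\kappa_h(d(x,y),r),
\]
which is \eqref{eq:def}.

Finally, let $x\ne y$ and $r=e^{-Kh}d(x,y)$. By \eqref{eq:two} the set $\{d_B\le r\}$ has $p_h(x,\cdot)$-measure at least $1/2$, and $f\le c+r\Lip(f)$ on this set. Therefore $M_hf(x)\le M_hf(y)+r\Lip(f)$.
\end{proof}

The second proposition compares the scheme with any sets that satisfy \eqref{eq:def}.

\begin{proposition}\label{prop:comp}
Let $\hh=(h_1,\dots,h_n)$.
\begin{enumerate}
\item If $E_{j-1}\flow{h_j}E_j$ for $1\le j\le n$ and $E_n\ne\emptyset$, then $M_\hh d_{E_0}\le m_\hh\circ d_{E_n}$.
\item Let $u_0,\dots,u_n$ be real functions on $X$, with $u_0$ Lipschitz, such that $\{u_{j-1}\in J\}\flow{h_j}\{u_j\in J\}$ for all $j$ and all open intervals $J$. Then
\[
\|u_n-M_\hh u_0\|_\infty\le m_\hh(0)\Lip(u_0).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
All the sets $E_j$ in (1) are nonempty. With $r=m_{h_j}(d_{E_j}(x))$, inequality \eqref{eq:def} gives $p_{h_j}(x,\{d_{E_{j-1}}\le r\})\ge1/2$. This means that
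\[
M_{h_j}d_{E_{j-1}}\le m_{h_j}\circ d_{E_j}.
\]
Since medians preserve order and commute with increasing functions, (1) follows by induction.

For (2), fix $x\in X$ and $\eps>0$. Put $c=u_n(x)$, $L=\Lip(u_0)$ and $E_j=\{|u_j-c|<\eps\}$. Then $x\in E_n$, and
\[
c-\eps-Ld_{E_0}\le u_0\le c+\eps+Ld_{E_0}.
\]
Applying $M_\hh$ and using (1), we obtain $|M_\hh u_0(x)-c|\le\eps+Lm_\hh(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L=\Lip(f)$. If $u$ is a level set flow starting from $f$, then Proposition~\ref{prop:comp}(2) applies to $u_j=u(t_j,\cdot)$ and gives \eqref{eq:err}. Since $m_\hh(0)\to0$ as $|\hh|\to0$, this proves uniqueness.

We turn to existence. By Proposition~\ref{prop:step} and \eqref{eq:trans}, every Lipschitz $g$, every set $J\subset\R$ and every partition $\hh'$ of an interval of length $\tau$ satisfy
\begin{equation}\label{eq:exact}
\{g\in J\}\flow{\tau}\{M_{\hh'}g\in J\}.
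\end{equation}
Let $\hh$ be a partition of $[0,t]$ and $\hh'$ a refinement of it. Let $u_j$ be the value at time $t_j$ of the scheme with steps $\hh'$ started from $f$. By \eqref{eq:exact} we may apply Proposition~\ref{prop:comp}(2), and so
\[
\|M_{\hh'}f-M_\hh f\|_\infty\le Lm_\hh(0).
\]
Any two partitions have a common refinement. Hence $M_\hh f$ converges uniformly as $|\hh|\to0$. We call the limit $S_tf$, and put $S_0f=f$. The limit satisfies \eqref{eq:err} and $\Lip(S_tf)\le e^{-Kt}L$, and $S_t$ inherits order preservation and the contraction property from $M_\hh$. Using partitions of $[0,s+t]$ that contain the point $s$, we get $S_{t+s}=S_tS_s$.

Let $J$ be open and $S_tf(y)\in J$. Then $M_\hh f(y)\in J$ for a fine enough partition, so $\{f\in J\}\flow{t}\{y\}$ by \eqref{eq:exact}. Thus $\{f\in J\}\flow{t}\{S_tf\in J\}$. Replacing $f$ by $S_sf$, we conclude that $u(t,\cdot)=S_tf$ is a level set flow. If $\phi$ is Lipschitz, then $\phi\circ u$ is a level set flow too, and uniqueness gives $S_t(\phi\circ f)=\phi\circ S_tf$.

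To prove continuity, apply \eqref{eq:err} with a single step to $g=S_tf$:
\[
|S_\tau g(x)-g(x)|\le e^{-Kt}L\big(m_\tau(0)+M_\tau d_{\{x\}}(x)\big).
\]
The last factor does not depend on $t$, and it tends to $0$ with $\tau$ by Remark~\ref{rem:heat}(2). Since $u$ is Lipschitz in $x$, locally uniformly in $t$, it is continuous.

Finally, for $f(y)=|y|$ on the weighted line we have $M_\hh f(y)=m_\hh(|y|)$. Hence $S_tf(y)=e^{-Kt}|y|$, and the error at $y=0$ equals $m_\hh(0)$.
\end{proof}

\begin{cor}\label{cor:avoid}
\begin{enumerate}
\item Any two weak flows satisfy
\[
\dist(E_t,F_t)\ge e^{Kt}\dist(E_0,F_0).
\]
\item Let $X$ be proper and $f$ Lipschitz. Then $\{S_tf\in J\}$ is a weak flow also for closed $J\subset\R$. The family $\{S_tf=c\}$ is the largest weak flow starting from $\{f=c\}$. In particular it depends only on this set.
\end{enumerate}
\end{cor}

\begin{proof}
Letting $|\hh|\to0$ in Proposition~\ref{prop:comp}(1), we find that a weak flow with $E_t\ne\emptyset$ satisfies
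\begin{equation}\label{eq:Sd}
S_td_{E_0}\le e^{-Kt}d_{E_t}.
\end{equation}
For (1) we may assume that $E_t$ and $F_t$ are nonempty. Put $\delta=\dist(E_0,F_0)$. Then $d_{E_0}\ge\delta-d_{F_0}$, and so
\[
\delta\le S_td_{E_0}+S_td_{F_0}\le e^{-Kt}(d_{E_t}+d_{F_t}).
\]
Taking the infimum over $E_t$ proves (1).

For (2), let $J_\eps$ be the open $\eps$-neighborhood of $J$. As $X$ is proper, the distance from $\{S_sf\in J_\eps\}$ increases to the distance from $\{S_sf\in J\}$ as $\eps\to0$. Hence \eqref{eq:def} passes to the limit. If $(E_t)$ is any weak flow starting from $\{f=c\}$, then $|f-c|\le\Lip(f)d_{E_0}$, and \eqref{eq:Sd} shows that $S_tf=c$ on $E_t$.
\end{proof}

\section{Stability and the smooth case}\label{sect:stab}

Let $X_i$ be $\RCD(K,\infty)$ spaces that converge to $X$ in the pointed measured Gromov sense. We regard all of them as subsets of a complete separable metric space that realizes the convergence. By \cite[Section~7.2]{GMS}, the heat kernel measures $p_t^i(x_i,\cdot)$ converge weakly to $p_t(x,\cdot)$ whenever $X_i\ni x_i\to x\in X$. We write $f_i\to f$ if $f_i(x_i)\to f(x)$ for all such sequences.

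\begin{theorem}\label{thm:stab}
Let $f_i$ and $f$ be $L$-Lipschitz functions on $X_i$ and $X$, with $f_i\to f$. Then $S^i_tf_i\to S_tf$ for every $t>0$.
\end{theorem}

\begin{proof}
Let $x_i\to x$. By Skorokhod's theorem there are random points $\xi_i\in X_i$ and $\xi\in X$, with laws $p_h^i(x_i,\cdot)$ and $p_h(x,\cdot)$, such that $\xi_i\to\xi$ almost surely. Then $f_i(\xi_i)\to f(\xi)$ almost surely. Since $f(\xi)$ has a unique median, the medians converge. Thus $M_h^if_i\to M_hf$, and by induction $M^i_\hh f_i\to M_\hh f$ for each partition $\hh$. The constant in \eqref{eq:err} is the same for all the spaces, so
\[
\limsup_{i\to\infty}|S_t^if_i(x_i)-S_tf(x)|\le2Lm_\hh(0).
\]
Now let $|\hh|\to0$.
\end{proof}

Next let $X$ be a complete Riemannian manifold with $\mu=e^{-V}{\rm vol}$, where $V$ is smooth and ${\rm Ric}+\nabla^2V\ge K$. We take $\dv$ and $\Delta$ with respect to $\mu$. We use the definition of viscosity solution in the form given in \cite{BG}. A continuous $u$ is a subsolution of \eqref{eq:level} if, whenever $\varphi$ is smooth and $u-\varphi$ has a local maximum at a point with $t>0$, the following holds at that point:
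\[
\partial_t\varphi\le|D\varphi|\dv\frac{D\varphi}{|D\varphi|}\ \text{ if }D\varphi\ne0,\qquad
\partial_t\varphi\le0\ \text{ if }D\varphi=0\text{ and }D^2\varphi=0 .
\]
It is a solution if $u$ and $-u$ are subsolutions.

\begin{theorem}\label{thm:smooth}
On such a manifold, $u(t,\cdot)=S_tf$ is a viscosity solution of \eqref{eq:level}.
\end{theorem}

\begin{remark}
Hence $S_t$ is the classical level set flow wherever viscosity solutions are known to be unique, as in \cite{CGG,ES,Il}. By Theorem~\ref{thm:stab}, the classical flows on closed manifolds with a uniform lower Ricci bound converge along with the manifolds, and their limit is determined by the limit space and the limit of the initial data.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
It is enough to show that $u$ is a subsolution. Suppose that $u\le\varphi$ near $(t_0,x_0)$, with equality at this point, and put $c=u(t_0,x_0)$. The sets $E_t=\{u(t,\cdot)\ge c\}$ form a weak flow by Corollary~\ref{cor:avoid}, and $x_0\in E_{t_0}$.

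Assume first that $D\varphi(t_0,x_0)\ne0$. Let $\rho(t,\cdot)$ be the signed distance from the hypersurface $\{\varphi(t,\cdot)=c\}$, positive where $\varphi<c$. In a small neighborhood of $(t_0,x_0)$ it is smooth and $\rho(t,\cdot)\le d_{E_t}$. For small $a>0$ the point $x_a=\exp_{x_0}(aD\rho(t_0,x_0))$ satisfies $\rho(t_0,x_a)=d_{E_{t_0}}(x_a)=a$. Choose a smooth cutoff $0\le\zeta\le1$ with small support that equals $1$ near $x_a$. Then $\zeta\rho(t_0-\tau,\cdot)\le d_{E_{t_0-\tau}}$ on $X$ for small $\tau$, and \eqref{eq:mean} gives
\[
a+\tau(\Delta\rho-\partial_t\rho)(t_0,x_a)\le a-Ka\tau+o(\tau).
\]
Letting $\tau\to0$ and then $a\to0$, we get $\partial_t\rho\ge\Delta\rho$ at $(t_0,x_0)$. At this point $\partial_t\rho=-\partial_t\varphi/|D\varphi|$ and $\Delta\rho=-\dv(D\varphi/|D\varphi|)$, so the required inequality follows.

Assume now that $D\varphi$ and $D^2\varphi$ vanish at $(t_0,x_0)$ and that $\partial_t\varphi>0$ there. By Taylor's formula, for each $R>1$ the set $E_{t_0-\tau}$ does not meet $B(x_0,R\sqrt\tau)$ if $\tau$ is small. On a smooth manifold $p_\tau(x_0,B(x_0,\sqrt\tau))\ge c_0>0$ for small $\tau$. Hence \eqref{eq:mean} gives $c_0(R-1)\sqrt\tau\le\mathbb E\,Y_\tau^0\le\sigma_\tau$. This is impossible for large $R$.
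\end{proof}

\section{Sets of finite perimeter: dissipation along the flow}\label{sect:per}

We return to the general setting. For a smooth flow the perimeter decreases at the rate of the squared $L^2$-norm of the velocity. The next theorem is an integrated version of this fact, with a constant that we do not claim to be optimal.

\begin{theorem}\label{thm:per}
Let $f$ be Lipschitz, $c\in\R$ and $E_t=\{S_tf>c\}$. Suppose that $E_0$ has finite measure and finite perimeter. If $t>0$ and $\mu(\{S_tf=c\})=0$, then $P(E_t)\le P(E_0)$ and
\[
\mu(E_t\triangle E_0)^2\le3t\,P(E_0)\big(P(E_0)-P(E_t)\big).
\]
\end{theorem}

\begin{remark}
For each $t$, the hypothesis $\mu(\{S_tf=c\})=0$ excludes only countably many $c$. The proof combines \eqref{eq:EO} with the Modica--Mortola trick; for related Euclidean estimates see \cite{EO,LO}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
Let $h=t/n$, and for $0\le j\le n$ put
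\[
A_j=\{M_h^jf>c\},\qquad v_j=T_{h/2}\chi_{A_j},\qquad e_j=H_h(A_j)=\int_Xv_j(1-v_j)\,d\mu .
\]
By \eqref{eq:MBO} we have $A_{j+1}=\{T_h\chi_{A_j}>1/2\}$. Thus these sets have finite measure, and the first integrand in \eqref{eq:EO} is nonpositive for $g=\chi_{A_j}$ and $g'=\chi_{A_{j+1}}$. With \eqref{eq:Led} this gives
\begin{equation}\label{eq:diss}
\|v_{j+1}-v_j\|_{L^2}^2\le e_j-e_{j+1},\qquad e_0\le(1+o(1))\sqrt{h/\pi}\,P(E_0).
\end{equation}
If $S_tf(x)>c$, then by \eqref{eq:err} the set $A_n$ contains a fixed ball about $x$ for all large $n$, and so $v_n(x)\to1$. Likewise $v_n(x)\to0$ if $S_tf(x)<c$. Hence $v_n\to\chi_{E_t}$ almost everywhere.

Define $\Psi\in C^1([0,1])$ by $\Psi(0)=0$ and $\Psi'(s)=\sqrt\pi\,s(1-s)/I(s)$. Then
\[
\Psi(1)=\sqrt\pi\int_\R\Phi(1-\Phi)\,dz=1 .
\]
The Lipschitz functions $\Psi(v_n)$ therefore converge to $\chi_{E_t}$ in $L^1$ on bounded sets. By \eqref{eq:grad},
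\[
\lip\Psi(v_n)\le\frac{\sqrt\pi\,e^{-Kh/2}}{\sigma_{h/2}}\,v_n(1-v_n).
\]
Since $\sigma_{h/2}/\sqrt h\to1$, we conclude that
\begin{equation}\label{eq:lsc}
P(E_t)\le\liminf_{n\to\infty}\sqrt{\pi/h}\;e_n .
\end{equation}
Together with \eqref{eq:diss} this gives $P(E_t)\le P(E_0)$.

For the second claim let $\Theta(s)=3s^2-2s^3$, so that $\Theta'(s)=6s(1-s)$. Then
\[
|\Theta(v_{j+1})-\Theta(v_j)|\le6v_j(1-v_j)|v_{j+1}-v_j|+6|v_{j+1}-v_j|^2 .
\]
We have $\|v_j(1-v_j)\|_{L^2}^2\le e_j/4\le e_0/4$. Integrating, summing over $j$, and using \eqref{eq:diss} and the Cauchy--Schwarz inequality, we obtain
\[
\|\Theta(v_n)-\Theta(v_0)\|_{L^1}\le3\big(n\,e_0(e_0-e_n)\big)^{1/2}+6e_0 .
\]
As $n\to\infty$ we have $\Theta(v_0)\to\chi_{E_0}$ in $L^1$ and $e_0\to0$. By Fatou's lemma, \eqref{eq:diss} and \eqref{eq:lsc},
\[
\mu(E_t\triangle E_0)^2\le\frac{9t}{\pi}P(E_0)\big(P(E_0)-P(E_t)\big).\qedhere
\]
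\end{proof}

\section{Minimal hypersurfaces: a min-max theorem}\label{sect:min}

In this section $X$ is compact. A \emph{sweepout} is a family of Borel sets $(E_c)_{0\le c\le1}$ such that $E_0=\emptyset$, $E_1=X$, and $c\mapsto\chi_{E_c}$ is continuous in $L^1(X)$. The \emph{width} of $X$ is
\[
W=\inf\ \sup_{c}P(E_c),
\]
where the infimum is taken over all sweepouts. If $X$ is an $\RCD(K,N)$ space with $N<\infty$ and more than one point, then $W<\infty$. Indeed, by the Bishop--Gromov inequality, concentric balls form a sweepout with bounded perimeter.

\begin{theorem}\label{thm:minmax}
Let $X$ be compact with $W<\infty$. Then there is a nonempty compact set $\Sigma\subset X$ with the following properties.
\begin{enumerate}
\item The constant family $E_t=\Sigma$ is a weak flow.
\item We have $\Delta d_\Sigma\le-Kd_\Sigma$ in $X\setminus\Sigma$, that is,
\[
\E(d_\Sigma,\varphi)\ge K\int_Xd_\Sigma\,\varphi\,d\mu
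\]
for every Lipschitz $\varphi\ge0$ with compact support in $X\setminus\Sigma$.
\item The Minkowski content of $\Sigma$ exists and satisfies
\[
0<\lim_{r\to0^+}\frac{\mu(\{d_\Sigma<r\})}{2r}\le W .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Property (1) contains a lower density bound at \emph{every} point $x\in\Sigma$, namely $p_t(x,\{d_\Sigma\le r\})\ge2\Phi(r/\sigma_t)-1$. So $\Sigma$ has no parts of higher codimension. If $K>0$, then any two nonempty compact sets with property (1) intersect, by Corollary~\ref{cor:avoid}(1). This is an analog of Frankel's theorem.
\end{remark}

We first find a nontrivial fixed point of thresholding. As in Birkhoff's construction of closed geodesics, we follow a member of a sweepout that never disappears. Since thresholding is not continuous, we soften it.

\begin{proposition}\label{prop:fix}
Let $(E_c)$ be a sweepout and $h>0$. There is a Borel function $0\le g\le1$ such that $v=T_hg$ takes the value $1/2$,
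\[
g=1\text{ a.e.\ on }\{v>\tfrac12\},\qquad g=0\text{ a.e.\ on }\{v<\tfrac12\},
\]
and $H_h(g)\le\sup_cH_h(E_c)$.
\end{proposition}

\begin{proof}
Let $\mathscr U$ be the set of measurable functions with values in $[0,1]$, with the $L^1$ topology. If $g_j\to g$ weakly$^*$ in $L^\infty$ and $g_j\in\mathscr U$, then $T_hg_j\to T_hg$ uniformly. This follows from $p_h(x,\cdot)\ll\mu$, \eqref{eq:grad} and the compactness of $X$.

For $0<\eps<1$ let $\psi_\eps(s)$ be the truncation of $\frac12+(s-\frac12)/\eps$ to $[0,1]$, and put $R_\eps g=\psi_\eps(T_hg)$. The map $R_\eps$ is continuous on $\mathscr U$. It sends a neighborhood of the constant $0$ to $0$, and a neighborhood of the constant $1$ to $1$. Hence the sets
\[
\{c:\ R_\eps^n\chi_{E_c}=i\text{ for some }n\},\qquad i=0,1,
\]
are relatively open in $[0,1]$, disjoint and nonempty. Choose $c$ in neither of them, and put $g_n=R_\eps^n\chi_{E_c}$.

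Each $T_hg_n$ takes the value $1/2$. Indeed, if $s=\max T_hg_n<1/2$, then $g_{n+k}\le\psi_\eps^{\circ k}(s)$, and this is $0$ for large $k$. In the same way $\min T_hg_n\le1/2$, and $X$ is connected.

For $v\in[0,1]$ the number $\psi_\eps(v)$ minimizes $s\mapsto s(1-2v)-\eps s(1-s)$ on $[0,1]$, and this function has second derivative $2\eps$. Therefore, by \eqref{eq:EO}, the functional $\mathscr L(g)=H_h(g)-\eps\int_Xg(1-g)\,d\mu$ satisfies
\[
\mathscr L(g_{n+1})\le\mathscr L(g_n)-\eps\|g_{n+1}-g_n\|_{L^2}^2 .
\]
As $\mathscr L$ is bounded below, we can choose $n$ so that $g^\eps=g_n$ satisfies
\[
\|R_\eps g^\eps-g^\eps\|_{L^2}\le\eps,\qquad H_h(g^\eps)\le\sup_cH_h(E_c)+\eps\mu(X).
\]

Along a sequence $\eps\to0$, both $g^\eps$ and $R_\eps g^\eps$ converge weakly$^*$ to some $g\in\mathscr U$, and $T_hg^\eps\to v=T_hg$ uniformly. Hence $v$ takes the value $1/2$ and $H_h(g^\eps)\to H_h(g)$. Finally, $R_\eps g^\eps$ tends pointwise to $1$ on $\{v>1/2\}$ and to $0$ on $\{v<1/2\}$.
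\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minmax}]
For $h>0$ apply Proposition~\ref{prop:fix} to a sweepout with $\sup_cP(E_c)\le W+h$, and let $\Sigma_h=\{v=1/2\}$. For $y\in\Sigma_h$,
\[
p_h(y,\{v\ge\tfrac12\})\ge T_hg(y)=\tfrac12,\qquad p_h(y,\{v\le\tfrac12\})\ge T_h(1-g)(y)=\tfrac12 .
\]
Thus $M_hv=1/2$ on $\Sigma_h$. By Proposition~\ref{prop:step} and \eqref{eq:trans}, we have $\Sigma_h\flow{nh}\Sigma_h$ for all $n$. So, by \eqref{eq:phi},
\begin{equation}\label{eq:stath}
T_{nh}(\phi\circ d_{\Sigma_h})\ge(Q_{nh}\phi)\circ d_{\Sigma_h}
\end{equation}
for continuous nonincreasing $\phi\ge0$.

Choose a sequence $h\to0$ along which $\Sigma_h$ converges in the Hausdorff distance to a nonempty compact set $\Sigma$. Then $d_{\Sigma_h}\to d_\Sigma$ uniformly. Given $t>0$, take $n=\lceil t/h\rceil$ in \eqref{eq:stath} and pass to the limit:
\begin{equation}\label{eq:stat}
T_t(\phi\circ d_\Sigma)\ge(Q_t\phi)\circ d_\Sigma .
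\end{equation}
Letting $\phi$ decrease to $\chi_{[0,r]}$ proves (1).

For $\varphi$ as in (2), inequality \eqref{eq:mean} gives $T_\tau d_\Sigma\le e^{-K\tau}d_\Sigma+o(\tau)$ uniformly on the support of $\varphi$. Hence
\[
\E(d_\Sigma,\varphi)=\lim_{\tau\to0}\frac1\tau\int_X(d_\Sigma-T_\tau d_\Sigma)\varphi\,d\mu\ge K\int_Xd_\Sigma\,\varphi\,d\mu .
\]

It remains to prove (3). Put $\phi_h(y)=\Phi(-e^{-Kh}y/\sigma_h)$. The function $\Phi^{-1}(v)$ vanishes on $\Sigma_h$ and is Lipschitz with constant $e^{-Kh}/\sigma_h$. Therefore $\min\{v,1-v\}\ge\phi_h\circ d_{\Sigma_h}$, and by \eqref{eq:Led},
\[
\int_X\phi_h\circ d_{\Sigma_h}\,d\mu\le\int_X\big(g(1-v)+(1-g)v\big)\,d\mu=2H_h(g)\le2\ell_h(W+h).
\]
The integral of $\phi_h(|y|)$ over $\R$ is $\alpha_h=2e^{Kh}\sigma_h/\sqrt{2\pi}$, and $2\ell_h/\alpha_h\to1$. The functions $\alpha_h^{-1}\phi_h(|y|)$ form an approximate identity. Hence, as $h\to0$ with $n=\lceil t/h\rceil$, the functions $Q_{nh}(\alpha_h^{-1}\phi_h)$ converge uniformly to
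\[
q_t(a)=\sigma_t^{-1}\Phi'(e^{-Kt}a/\sigma_t).
\]
Let $\nu$ be the image of $\mu$ under $d_\Sigma$. We integrate \eqref{eq:stath} over $X$, with $\phi=\alpha_h^{-1}\phi_h$, and obtain in the limit
\begin{equation}\label{eq:area}
\int q_t\,d\nu\le W\qquad\text{for every }t>0 .
\end{equation}
In particular $\nu(\{0\})=0$.

Next let $0\le\psi\in C_c^\infty(0,\infty)$ and $\phi(y)=\int_y^\infty\psi(s)e^{Ks^2/2}\,ds$. Integrating \eqref{eq:stat} over $X$ gives $\int(Q_t\phi-\phi)\,d\nu\le0$. As $t\to0$,
\[
\frac{Q_t\phi-\phi}{t}\to\phi''-Ky\phi'=-\psi'e^{Ky^2/2}
\]
uniformly on bounded sets. Thus $\int\psi'e^{Ky^2/2}\,d\nu\ge0$ for all such $\psi$. This means that $d\nu=\varrho(y)e^{-Ky^2/2}\,dy$ with $\varrho$ nonincreasing. So the limit in (3) exists and equals $\varrho(0+)/2$. It is positive because $\nu\ne0$. Finally, substituting $y=\sigma_tz$ in \eqref{eq:area} and letting $t\to0$, we get $\varrho(0+)/2\le W$ from Fatou's lemma.
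\end{proof}

\section{Appendix}\label{sect:app}

Here we derive Proposition~\ref{prop:BL} from Remark~\ref{rem:heat}. The argument is that of Bakry and Ledoux \cite{BL}. We include it because we need the inequalities at every point and for measures of infinite mass.

\begin{proof}[Proof of Proposition~\ref{prop:BL}]
Let $g$ be Lipschitz with bounded support and $0\le g\le1$. For $0<\eps<1/2$ put $v_s=\eps+(1-2\eps)T_sg$. For a nonnegative $\varphi\in L^1(X)\cap L^\infty(X)$ define
\[
\Lambda(s)=\int_XT_{t-s}\varphi\;I(v_s)\,d\mu,\qquad0\le s\le t .
\]
The function $I$ is smooth on $[\eps,1-\eps]$ and satisfies $II''=-1$. Also, $I(v_s)-I(\eps)\in W^{1,2}(X)$. Hence $\Lambda$ is continuous, and the chain rule and integration by parts give, for $0<s<t$,
\begin{equation}\label{eq:Lambda}
\Lambda'(s)=\int_XT_{t-s}\varphi\,\frac{|Dv_s|^2}{I(v_s)}\,d\mu .
\end{equation}

By the Cauchy--Schwarz inequality and Remark~\ref{rem:heat}(4),
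\[
\Lambda(s)\Lambda'(s)\ge\Big(\int_XT_{t-s}\varphi\,|Dv_s|\,d\mu\Big)^2\ge e^{2K(t-s)}\Big(\int_X\varphi\,|Dv_t|\,d\mu\Big)^2 .
\]
Integration in $s$ gives $\Lambda(t)\ge e^{Kt}\sigma_t\int_X\varphi|Dv_t|\,d\mu$. Since $\varphi$ is arbitrary,
\begin{equation}\label{eq:ae}
|Dv_t|\le e^{-Kt}\sigma_t^{-1}I(v_t)\qquad\text{a.e.}
\end{equation}
By Remark~\ref{rem:heat}(3), the continuous function $\Phi^{-1}(v_t)$ is Lipschitz with constant $e^{-Kt}/\sigma_t$. Letting $\eps\to0$, we obtain \eqref{eq:rev} for this $g$. The general case follows by approximation in $L^1(p_t(x,\cdot)+p_t(y,\cdot))$.

To prove \eqref{eq:iso}, we estimate one factor $|Dv_s|$ in \eqref{eq:Lambda} by \eqref{eq:ae} and the other by Remark~\ref{rem:heat}(4). This gives
\[
\Lambda'(s)\le\frac{e^{-2Ks}}{\sigma_s}\int_X\varphi\,T_t|Dg|\,d\mu .
\]
Since $e^{-2Ks}/\sigma_s$ is the derivative of $\sigma_s$, integrating in $s$ and letting $\eps\to0$ yields
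\begin{equation}\label{eq:Bob}
I(T_tg)\le T_tI(g)+\sigma_tT_t|Dg| .
\end{equation}
This holds at every point, because both sides are continuous.

We may assume that $A$ is bounded and $p_t(x,A)>0$, since an unbounded set can be exhausted by bounded ones. Put $F(r)=p_t(x,\{d_A\le r\})$ and apply \eqref{eq:Bob} to $g=(1-(d_A-r)_+/\delta)_+$. By locality, $|Dg|\le\delta^{-1}\chi_{\{r<d_A\le r+\delta\}}$ almost everywhere. As $\delta\to0$, we have $g\to\chi_{\{d_A\le r\}}$ and $I(g)\to0$ pointwise. Hence $I(F(r))\le\sigma_tF'(r)$ for almost every $r$. The nondecreasing function $\Phi^{-1}\circ F$ therefore has derivative at least $1/\sigma_t$ almost everywhere on $\{F<1\}$. As $F(0)\ge p_t(x,A)$, inequality \eqref{eq:iso} follows.
\end{proof}

\end{document}
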